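\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\bF}{\mathbf F}
\newcommand{\dom}{\preccurlyeq}
\newcommand{\ty}[1]{\langle #1\rangle}

\begin{document}

\title{The nuclear dimension of an extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nuclear dimension of an arbitrary extension of C$^*$-algebras is the maximum of the nuclear dimensions of the ideal and the quotient. This solves Problem LXXXII in the list of Schafhauser, Tikuisis and White.
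\end{abstract}

\maketitle

\section*{Introduction}

The nuclear dimension of Winter and Zacharias (\cite{WZ10}) carries covering dimension from spaces to C$^*$-algebras. It counts the order zero maps, or \emph{colours}, needed to approximate the identity map through finite dimensional algebras. Its finiteness is the regularity hypothesis in the classification of simple nuclear C$^*$-algebras. Its exact value is known for simple algebras (\cite{CETWW}), for $\mathcal O_\infty$-stable algebras (\cite{BGSW}) and, by a recent preprint, for $\mathcal Z$-stable algebras (\cite{OAI}).

Its behaviour under extensions has been less clear. For an ideal $J$ of $A$, Winter and Zacharias proved that
\[
\max\{\dimnuc J,\dimnuc A/J\}\le\dimnuc A\le\dimnuc J+\dimnuc A/J+1 .
\]
For separable commutative algebras the lower bound is attained, by the sum theorem of dimension theory. Whether it is always attained is \cite[Problem LXXXII]{STW}.

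Brake and Winter gave a positive answer for the Toeplitz algebra (\cite{BW}). Their method was developed to treat the Cuntz--Toeplitz algebras (\cite{Ea}) and essential extensions of $C(X)$ by the compact operators or by a stable Kirchberg algebra (\cite{GT,ENSW}). Evington proved that $\dimnuc A\le\dimnuc J+1$ for separable full extensions with stable ideal and nuclear $\mathcal O_\infty$-stable quotient (\cite{Ev}). Most recently, Evington, Faurot and Schafhauser bounded the nuclear dimension of any separable full extension with stable ideal by the maximum of $\dimnuc J+1$ and a ``faithful'' nuclear dimension of the quotient (\cite{EFS}).

We settle the problem in general.

\begin{theorem}\label{main}
Let $0\to J\to A\to B\to0$ be an extension of C$^*$-algebras. Then
\[
\dimnuc A=\max\{\dimnuc J,\dimnuc B\}.
\]
\end{theorem}

Combining this with \cite[Theorem A]{BGSW} gives part (i) of the next corollary, which is the sharp form of the main theorem of \cite{Ev}, with no fullness or stability assumption. Part (ii) follows by transfinite induction and \cite[Proposition 2.3]{WZ10}.

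\begin{corollary}
\begin{enumerate}[(i)]
\item If $A/J$ is non-zero, separable, nuclear and $\mathcal O_\infty$-stable, then $\dimnuc A=\max\{1,\dimnuc J\}$.
\item If $(J_\lambda)$ is a composition series of $A$, of any ordinal length, then $\dimnuc A=\sup_\lambda\dimnuc(J_{\lambda+1}/J_\lambda)$.
\end{enumerate}
\end{corollary}

The proof of Theorem \ref{main} has two parts and uses no classification theorem. Let $n$ be the maximum in question. First we add the $i$-th colour of the quotient to the $i$-th colour of a much finer approximation of the ideal, imitating the union theorem for asymptotic dimension (\cite{BD}). This gives a central partition of unity $e_0,\dots,e_n$ in which each $e_i$ is a single colour up to an error of small rank. The conclusion is similar in spirit to the tracial nuclear dimension of \cite{FL}.

The second part removes the error. We replace $e_i$ by an element of the form
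\begin{equation}\label{dagger}
w_i=(1-\mu(p)-P)e_i+\mu_i(p)+\sum_k\mu_i(k/\ell)P_k,\tag{$\dagger$}
\end{equation}
which has enough spectrum to absorb perturbations of small rank. Elements of full spectrum play a related role in \cite{BGSW,Ev,EFS}. The difficulty is that such spectrum is unavailable in representations of small rank. It has to be switched on gradually, and nothing can absorb errors while this happens. We handle the transition with almost invariant pieces of bounded size, called \emph{tiles}. Each colour has its own tiles, and we arrange that $p$ is almost unitarily equivalent to an element built from the tiles of any one colour.

Our comparison lemmas follow Robert (\cite{Ro}) and Robert--Tikuisis (\cite{RT}). Lemma \ref{split} is a variant of a splitting theorem for tensor powers from \cite{OAI}, and we include a proof.

\subsection*{Structure of paper}
Section \ref{s1} sets up notation and comparison results. Section \ref{s2} merges the colours of the ideal and the quotient. Section \ref{s3} constructs orthogonal elements in relative commutants, Section \ref{s4} proves the absorption theorem, and Section \ref{s5} constructs tiles. Theorem \ref{main} is proved in Section \ref{s6}.

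\section{Preliminaries}\label{s1}

\subsection{Notation}
Until Section \ref{s6}, $A$ is a separable unital C$^*$-algebra with $\dimnuc A\le m<\infty$. We fix a free ultrafilter $\omega$ on $\N$ and put
\[
D=A_\omega,\qquad \cC=D_\omega\cap A'.
\]
Note that $D_\omega$ is itself an ultrapower of $A$, along an ultrafilter on $\N\times\N$. Representing sequences for $D$ are indexed by $\nu$. The \emph{$\epsilon$-test} is \cite[Lemma A.1]{Ki}.

We write $\precsim$ for Cuntz subequivalence and $[x]$ for Cuntz classes. If $x\precsim y$ and $\epsilon>0$, then $(x-\epsilon)_+=v^*v$ with $vv^*\in\her(y)$, and the polar decomposition of $v$ embeds $\her(v^*v)$ in $\her(y)$. If $x_\nu\precsim(y_\nu-\delta)_+$ for $\omega$-most $\nu$, then $x\precsim(y-\delta')_+$ for all $\delta'<\delta$.

For positive contractions, $x\lhd y$ means $yx=x$. We write $x\dom y$ if there is a matrix $v$, called a \emph{witness}, with $v^*v=x$ and $yv=v$. In that case $x'\dom y$ for every positive contraction $x'\in\her(x)$. We put $\partial x=x-x^2$.

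\subsection{Order zero maps and zero dimensional elements}
A c.p.c.\ order zero map $\phi$ on a unital algebra $F$ has the form $h\pi_\phi(\cdot)$, where $h=\phi(1)$ commutes with the $^*$-homomorphism $\pi_\phi$ (\cite{WZ09}). We write $\Phi(g\otimes x)=g(h)\pi_\phi(x)$ for $g\in C_0(0,1]$. Suppose $F$ is finite dimensional. Then order zero maps on $F$ lift along quotient maps (\cite{Lo}). We call $\her(h)\cap\pi_\phi(F)'$ the \emph{multiplicity algebra} of $\phi$. For a positive contraction $y$ in it, $x\mapsto x\otimes y:=\pi_\phi(x)y$ is again c.p.c.\ order zero.

\begin{definition}
A positive contraction $x$ in an ultrapower of $\M_k(A)$ is \emph{zero dimensional} if $xa=\phi(\psi(a))$ for all $a\in A$, where $\psi$ and $\phi$ are induced by c.p.c.\ maps $\psi_\nu:A\to F_\nu$ and c.p.c.\ order zero maps $\phi_\nu:F_\nu\to\M_k(A)$, with $F_\nu$ finite dimensional.
\end{definition}

Zero dimensional elements commute with $A$. They are preserved by direct sums, by conjugation with unitaries commuting with $A$ and, by the $\epsilon$-test, by norm limits.

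\begin{lemma}\label{orth}
A sum of two orthogonal zero dimensional elements is zero dimensional.
\end{lemma}
\begin{proof}
In any unital C$^*$-algebra, $v^*v\oplus0$ and $vv^*\oplus0$ are approximately unitarily equivalent. So it suffices to show that $x$ is zero dimensional whenever $x\oplus0$ is. Let $p$ be the unit of the corner containing $x$, and let $q_\nu$ be the spectral projection of $\psi_\nu(1)$ for $[\eta,1]$. The support projection $s_\nu$ of $k_\nu=(\phi_\nu(q_\nu)-\eta)_+$ satisfies $\|(1-p)s_\nu\|\to0$. Hence the polar part $w_\nu$ of $pk_\nu$ conjugates $\her(k_\nu)$ into the corner, and $w_\nu k_\nu-k_\nu\to0$. The maps $q_\nu\psi_\nu(\cdot)q_\nu$ and $\mathrm{Ad}(w_\nu)\circ(\phi_\nu-\eta)_+$ now approximate $a\mapsto xa$ within $O(\sqrt\eta)$.
\end{proof}

Write $\bF=\prod_{\nu\to\omega}F_\nu$. A \emph{model} for $x\in D$ is a triple $(\phi,\sigma,c)$, with $\phi$ as above, $\sigma:D\to\bF$ induced by u.c.p.\ maps $A\to F_\nu$, and $c\in\bF$ a positive contraction, such that $x=\phi(c)$ and
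\begin{equation}\label{model}
[c,\sigma(a)]=0,\qquad c\sigma(ab)=c\sigma(a)\sigma(b),\qquad\phi(c)a=\phi(c\sigma(a))
\end{equation}
for $a,b\in A$. An element with a model is zero dimensional. Moreover,
\begin{equation}\label{act}
\Phi(g\otimes y)a=\Phi(g\otimes y\sigma(a)),\qquad y\in\overline{\bF c}.
\end{equation}

\begin{lemma}\label{models}
Suppose $x\in D\cap A'$ and $xa=\sum_i\phi_i(\psi_i(a))$ for all $a\in A$, with finitely many $\phi_i,\psi_i$ as above. Then each $\phi_i(\psi_i(1))$ has a model.
\end{lemma}
\begin{proof}
After rescaling on each simple summand, we may assume that $\phi_i$ is isometric. Write $\psi_i=c_i^{1/2}\sigma_i(\cdot)c_i^{1/2}$ with $\sigma_i$ u.c.p., and put
\[
Y_i=\phi_i(c_i)^{1/2}a-\phi_i^{1/2}(\sigma_i(a)c_i^{1/2}).
\]
The Schwarz inequality gives $\sum Y_i^*Y_i\le a^*xa-a^*xa-xa^*a+xa^*a=0$. Thus $Y_i=0$ and $\phi_i(c_i)a=\phi_i(\psi_i(a))$, so $\phi_i(c_i)$ commutes with $A$. As $\phi_i^{1/2}$ is injective, the equations $Y_i=0$ for $a$, $a^*$, $b$ and $ab$ give \eqref{model}.
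\end{proof}

In particular, $1$ is a sum of $m+1$ elements with models. We fix these and call them the \emph{reference models}.

\subsection{Blocks}\label{blocks}
After passing to a subsequence, the errors in \eqref{model} tend to zero in the ordinary sense. We call the terms of the sequence \emph{stages}. Suppose compact subsets of $A$ have been chosen for each $\nu$. By using a sufficiently late stage as the $\nu$-th term, we obtain a new model for which \eqref{model} and \eqref{act} also hold on the elements of $D$ represented in those subsets. We then say that the model is \emph{fine} for these elements. If it is fine for a positive contraction $y\in D\cap A'$, then $(\phi,\sigma,c\sigma(y))$ is a model for $xy$.

A \emph{block} $\rho$ is a simple summand $B(H_\rho)$ of some $F_\nu$, with the corresponding components $\sigma_\rho,c_\rho$. We write $g_\rho\in A$ for the image under $\phi_\nu$ of a minimal projection of the block.

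A \emph{limit block} is an ultraproduct of spaces $H_\rho$ taken from stages tending to infinity. On any spectral subspace of $c$ away from zero, $\sigma$ is a unital representation of $A$. We shall use the following \emph{transfer principle}. Suppose a norm estimate that quantifies over only boundedly many vectors holds in all limit blocks. Then it holds in all blocks of sufficiently late stages, with an arbitrarily small extra error. This follows by taking an ultraproduct of counterexamples.

For a positive contraction $x$ in a matrix algebra over $A$, let $r_\rho(x,\delta)$ be the number of eigenvalues of $c_\rho^{1/2}\sigma_\rho(x)c_\rho^{1/2}$ greater than $\delta$.

\begin{lemma}\label{ranks}
For given positive contractions and positive constants, the following hold at all late stages of the reference models, with $\rho$ running over the blocks of all colours.
\begin{enumerate}[(i)]
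\item $[(x-(m+2)\delta)_+]\le\sum_\rho r_\rho(x,\delta)[(g_\rho-\delta)_+]$.
\item $\sum_\rho r_\rho(x,\delta)[(g_\rho-\delta')_+]\le(m+1)[(x-\delta\delta'/2)_+]$.
\item If $(x-\epsilon)_+\precsim(y-\delta)_+$, then $r_\rho(x,2\epsilon)\le r_\rho(y,\epsilon\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $x$ is approximately a sum of $m+1$ positive elements of the form $\bigoplus_\rho c_\rho^{1/2}\sigma_\rho(x)c_\rho^{1/2}\otimes g_\rho$, which gives (i) and (ii). For (iii), put $c'=(c-3\epsilon/2)_+$. Over $\bF$ we have
\[
(c\sigma(x)-3\epsilon/2)_+\precsim c'\sigma((x-\epsilon)_+)\precsim c'\sigma((y-\delta)_+)\precsim(c\sigma(y)-3\epsilon\delta/2)_+ .\qedhere
\]
\end{proof}

\subsection{Comparison}
For positive $z,b$ over $D$, write $z\lll b$ if for each $\epsilon>0$ there are $C,\delta>0$ such that
\[
L[(z-\epsilon)_+]\le C[(b-\delta)_+]\quad\text{for all }L\in\N.
\]
This relation persists when $b$ is replaced by an element generating a larger ideal, and it is closed under finite sums in $z$. Matrices can be replaced by their diagonal entries.

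The algebra $D$ has $m$-comparison (\cite[Theorem 1]{Ro} and \cite[Section 2.3]{RT}): if for each $j=0,\dots,m$ there is $k$ with $(k+1)[x]\le k[y_j]$, then $[x]\le\sum_j[y_j]$. Hence
\begin{equation}\label{mcomp}
z\lll b_0,\dots,b_m\quad\Longrightarrow\quad L[z]\le[b_0]+\dots+[b_m]\ \text{ for all }L.
\end{equation}

\begin{lemma}\label{riesz}
Let $x,y,b$ be positive contractions over $A$ with $K[x]\le K[y]+K'[b]$, and let $\epsilon>0$. Then $(x-\epsilon)_+=x_1+x_2$, where $x_1,x_2\ge0$ and
\[
[x_1]\le2(m+1)[y],\qquad\lfloor K/2K'\rfloor[x_2]\le(m+1)[b].
\]
\end{lemma}
\begin{proof}
Let $\delta=\epsilon/(m+3)$. By Lemma \ref{ranks}(iii), there is $\delta'>0$ such that $Kr_\rho(x,\delta)\le Kr_\rho(y,\delta')+K'r_\rho(b,\delta')$ at late stages. Thus each block satisfies $r_\rho(x,\delta)\le2r_\rho(y,\delta')$ or $Kr_\rho(x,\delta)\le2K'r_\rho(b,\delta')$. Split the sum in Lemma \ref{ranks}(i) accordingly, write $(x-\epsilon)_+=v_1^*v_1+v_2^*v_2$ with respect to this splitting, and apply Lemma \ref{ranks}(ii).
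\end{proof}

\begin{lemma}[cf.\ \cite{RT}]\label{central}
Let $B$ be separable and unital with $\dimnuc B\le m'$. There is a countable set $S_B$ of positive contractions in $B$ with the following property. Let $B$ be a unital subalgebra of $E=D$ or $D_\omega$, and let $x,y_0,\dots,y_{m'}$ be positive contractions over $E\cap B'$. Suppose that for all $b\in S_B$, $\epsilon>0$ and $i$ there is a matrix $v$ over $\overline{bE}$ with $v^*v=(xb-\epsilon)_+$ and $y_iv=v$. Then $x\dom y_0\oplus\dots\oplus y_{m'}$ over $E\cap B'$.
\end{lemma}
\begin{proof}
Let $S_B$ consist of the elements $(g_\rho-\eta)_+$, for rational $\eta>0$ and blocks $\rho$ of reference models for $B$. Fix $\eta$ and a stage. For $\rho$ of colour $i$, take $v_\rho$ as in the hypothesis for $b=(g_\rho-\eta)_+$ and $\epsilon=\eta$. Put $v_i=\sum_\rho c_\rho^{1/2}\otimes v_\rho$, so that $y_iv_i=v_i$. As the stage tends to infinity, $v_i$ asymptotically commutes with $B$ by \eqref{act}, and $\sum v_i^*v_i$ comes within $(2m'+3)\eta$ of $x$. Now apply the $\epsilon$-test.
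\end{proof}

The hypothesis holds, for example, if $xb\precsim y_i^\circ b$ for some $y_i^\circ\lhd y_i$ commuting with $B$.

\section{Merging the colours}\label{s2}

\begin{proposition}\label{merge}
Let $J$ be an ideal of $A$ with $\dimnuc J\le n$ and $\dimnuc A/J\le n$. Let $M\in\N$, $\delta>0$, and let $\cG\subseteq A$ be a finite set of positive contractions. There are positive contractions $e_i,f_i,z_i\in D\cap A'$, for $i=0,\dots,n$, such that
\begin{enumerate}[(i)]
\item $\sum e_i=1$ and each $f_i$ is zero dimensional;
\item $\|(1-z_i)(e_i-f_i)\|\le\delta$;
\item $M[(z_ia-\delta)_+]\le2[a]$ for all $a\in\cG$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $L>M|\cG|$. We begin with a pigeonhole argument. Let $(\phi,\sigma,c)$ be a model and $\chi\in C_0(0,1]$ a positive contraction. Let $y_1,\dots,y_L\in\her(c)$ be orthogonal positive contractions commuting with $\sigma(A)$. We claim that one can assign an index $l$ to each block so that, with $p_l\in\bF$ the resulting central projections,
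\begin{equation}\label{thin}
z=\sum_l\Phi(\chi\otimes p_ly_l)\quad\text{satisfies}\quad M[(za-\delta)_+]\le[a],\quad a\in\cG.
\end{equation}
Indeed, lift the elements $y_l\sigma(a)$ to orthogonal positive elements, and let $q_l$ be their spectral projections for $(\delta,\infty)$. In each block, fewer than $M$ indices $l$ have $M\operatorname{rank}q_l>\sum_{l'}\operatorname{rank}q_{l'}$. Assign an index that is not of this kind for any $a\in\cG$. Then
\[
M[(za-\delta)_+]\le\big[\Phi(\chi\otimes\textstyle\sum_lq_l)\big]\le\big[\Phi(\chi\otimes\sum_ly_l)a\big]\le[a].
\]

Next take models for a partition of unity of $A/J$ with $n+1$ colours. As in \cite[Proposition 2.9]{WZ10}, lift their order zero maps, cut down by $1-k_\nu$ with $k_\nu$ far out in a quasicentral approximate unit of $J$, and perturb to order zero maps. This gives models $(\phi_i,\sigma_i,c_i)$ for elements $u_i\in D$ with $\sum u_i=1-k$. Here $k\in J_\omega$ commutes with $A$ and with the ranges of the $\phi_i$.

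By Lemma \ref{models}, the element of $J_\omega\cap A'$ defined by a quasicentral approximate unit is a sum of $n+1$ elements with models. Pass to stages so late that their sum is a unit for $k$, and that the models are fine for $k$ and for the ranges of the $\Phi_i$. Multiplying by $k$ gives elements $v_i$, with models fine for those ranges, such that $\sum v_i=k$. Put $e_i=u_i+v_i$.

Fix $i$ and omit it from the notation. Let $(\phi,\sigma,c)$ and $(\phi',\sigma',c')$ be the models of $u$ and $v$, and let $h=\phi(1)$. Take $\eta\le\delta/4$ with $1/\eta\in\N$, and take $\chi$ equal to $1$ on $[\eta/2,1]$. Choose disjoint closed intervals $I_1,\dots,I_L$ and orthogonal functions $0\le\beta_l\le1$, supported in $(\eta/2,\eta)$, with $\beta_l=1$ on $I_l$. Put $H=\Phi(\id\otimes\chi(c))\in D\cap A'$. Apply \eqref{thin} to the two models, with
\[
y_l=\sum_{j\ge0}\beta_l(c-j\eta)\qquad\text{and}\qquad y_l'=\chi(c')\sigma'(\beta_l(H))
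\]
respectively. The two resulting elements commute, and their maximum $z$ satisfies (iii). Let $p_l'$ be the projections for the second model, and put $v^{(l)}=\phi'(p'_lc')$.

In a block of the first model with assigned interval $I$, define positive contractive functions of $c$ as follows. Let $\gamma$ be $0$ below $I$ and $1$ above the midpoint of $I$. For $1\le j\le1/\eta$, let $\gamma_j$ be $1$ between the intervals $I+(j-1)\eta$ and $I+j\eta$, and be supported between their midpoints. Also choose functions $\theta_l\lhd\theta_l'$ that are $0$ below $I_l$ and $1$ above it. Put
\begin{gather*}
Y_j=\min\Big\{1,\ j\eta(h-\eta)_++\sum_lv^{(l)}\theta_l(h)\Big\},\\
f=\sum_j\pi_\phi(\gamma_j)Y_j+\sum_lv^{(l)}\big(1-\Phi(\theta_l'\otimes\gamma)\big).
\end{gather*}
All these elements commute, and the two sums defining $f$ are orthogonal. The second sum has a model, by fineness.

Each $Y_j$ commutes with $\pi_\phi(\bF)$. By averaging over the unitary groups of the $F_\nu$, we can represent it in the multiplicity algebras of the $\phi_\nu$. Let $q_j$ be the support projection of $\gamma_j$ at stage $\nu$. Then $(x_j)_j\mapsto\sum_jx_j\otimes Y_j$ is order zero on $\bigoplus_jq_jF_\nu q_j$. Composing it with $a\mapsto(\gamma_j^{1/2}\sigma(a)\gamma_j^{1/2})_j$ shows that the first sum is zero dimensional. Lemma \ref{orth} now gives (i).

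For (ii), consider a point of the joint spectrum at which $z<1$. If $h<\eta/2$ or $c$ lies below $I$, then $u\le\eta$ and $f=v$. Otherwise $H=h$, and $\gamma=\gamma_j=1$ for some $j$ with $|c-j\eta|\le\eta$. Moreover, either $v<\eta$, or $\theta_l(h)=\theta_l'(h)$ for the unique $l$ with $v^{(l)}\ne0$. In each case $|f-(hc+v)|\le4\eta$.
\end{proof}

\section{Orthogonal central elements}\label{s3}

We need a theorem of Knill, Laflamme and Viola (\cite{KLV}; see also \cite{LP}). For each $k$ there is $C_k$ such that any $k$ operators on a Hilbert space of dimension at least $C_kr$ compress to scalars on some subspace of dimension $r$.

\begin{lemma}\label{cones}
Let $\cA\subseteq D$ be a separable C$^*$-subalgebra, and let countably many pairs $z\lll b$ in $\cA$ be given. There are c.p.c.\ order zero maps $\kappa_0,\dots,\kappa_m:\M_2\to D\cap\cA'$ such that $t=\sum\kappa_i(1)$ satisfies $z\lll(t-\frac12)_+b$ for the given pairs, and $tb\lll b$ for every $b\in\cA_+$.
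\end{lemma}
\begin{proof}
We may assume that $z$ and $b$ are contractions. For rational $\epsilon>0$, choose $\delta$ as in the definition of $z\lll b$ for $\epsilon/2$. We shall find compatible c.p.c.\ order zero maps $\kappa_i:\M_L\to D\cap\cA'$ for all $L$ and, for each $(z,b,\epsilon)$ and $L$, rows $v_0,\dots,v_m$ over $D$ with
\begin{equation}\label{want}
\sum_iv_i^*v_i=(z-(2m+5)\epsilon)_+^{\oplus L},\quad\kappa_i(e_{11})v_i=v_i,\quad v_i^*bv_i\ge\epsilon\delta\,v_i^*v_i.
\end{equation}
The restrictions to $\M_2$ are then as required. Indeed, $v_i^*(t-\frac12)_+bv_i\ge\frac{\epsilon\delta}2v_i^*v_i$, which gives the first assertion. The second follows from $L[\kappa_i(1_{\M_2})b']\le[b']$, valid for all $L$ and $b'\in\cA_+$.

By the $\epsilon$-test, it suffices to work approximately, with one $L$, finitely many triples $(z,b,\epsilon)$, and a finite set $\cG\subseteq\cA$ of self-adjoint contractions. Fix a large integer $p$, and take reference models that are fine for $\cA$. In a block $\rho$, associate to each triple the number $r=r_\rho(z,2\epsilon)$ and the spectral subspace $E$ of $c_\rho^{1/2}\sigma_\rho(b)c_\rho^{1/2}$ for $(\epsilon\delta,\infty)$. By Lemma \ref{ranks}(iii), we can make $\dim E$ at least any prescribed multiple of $r$, in all blocks.

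Let $W$ be the set of words of length at most $2p+1$ in $c_\rho$ and $\sigma_\rho(\cG)$. Treat the triples in order of increasing $r$. For each, choose $E'\subseteq E$ of dimension $L^2r$ on which every word in $W$ compresses to a scalar. We also require $E'$ to be orthogonal to the images under $W$ of the subspaces chosen earlier, which imposes only $O(r)$ linear conditions.

For $j\le p$, the span of the words of length at most $j$ applied to $E'$ has the form $K_j\otimes E'$. The compressions of the generators to $K_p\otimes E'$ act on the first factor, and are tridiagonal for this filtration. Let $k$ be the average of the projections onto $K_0,\dots,K_{p-1}$. Then $k\otimes x$ commutes with the generators up to $2\|x\|/p$ for all $x\in B(E')$.

Write $E'=\C^L\otimes\C^{Lr}$. Summing $x\mapsto k\otimes x\otimes1$ over triples and blocks gives an order zero map $\kappa_i':\M_L\to\bF$ for each colour $i$. Put
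\[
\kappa_i(x)=\Phi_i\big(\chi\otimes\chi(c_i)\kappa_i'(x)\chi(c_i)\big),
\]
where $\chi\in C_0(0,1]$ is a positive contraction equal to $1$ above the smallest $\epsilon\delta$. For large $p$, these maps are as close as we like to being order zero and to commuting with $\cG$. Lemma \ref{ranks}(i) supplies rows $v_i$ satisfying \eqref{want}, with ranges in the direct sum of the modules $(e_{11}\C^L\otimes\C^{Lr})\otimes\overline{(g_\rho-2\epsilon)_+A}$.
\end{proof}

The $m+1$ maps in Lemma \ref{cones} need not be orthogonal. As in \cite{OAI}, we obtain orthogonal elements from a generic element of a tensor power. Let $\cU$ be the universal unital C$^*$-algebra generated by c.p.c.\ order zero maps $\kappa_0,\dots,\kappa_m$ on $\M_2$, and let $t=\sum\kappa_i(1)$. Tensor powers of $\cU$ are maximal.

\begin{lemma}\label{split}
For every $L$ there are $Q\in\N$ and positive contractions $y_l^\circ\lhd y_l$ in $\cU^{\otimes Q}$, for $l=1,\dots,L$, such that the $y_l$ are mutually orthogonal and $(t-\frac12)_+^{\otimes Q}$ lies in the ideal generated by each $y_l^\circ$.
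\end{lemma}
\begin{proof}
In an irreducible representation $\pi$ of a tensor power, the tensor factors generate commuting von Neumann factors. The algebraic tensor product of their images therefore acts faithfully. In particular, the joint spectrum of self-adjoint elements from different tensor factors is the product of their spectra.

Let $V$ be the real span of $1$ and the self-adjoint parts of the $\kappa_i(\M_2)$. Choose $Q_1$ with $2^{Q_1}-1>2Q_1\dim V$. Let $\Omega$ be the set of irreducible representations of $\cU^{\otimes Q_1}$ in which every copy of $t$ has norm at least $\frac12$. It is compact, being the set on which $\min\{1,2t\}^{\otimes Q_1}$ has norm at least $1$.

For $\pi\in\Omega$, each copy of $V$ has a non-scalar element in its image. Hence there are linear surjections $q_j:V\to\mathbb R^2$, with $q_j(1)=(1,0)$, such that $\bigotimes q_j$ factors through $\pi$. If $x\in V^{\otimes Q_1}$ and $\pi(x)$ is scalar, then $(\bigotimes q_j)(x)\in\mathbb R(1,0)^{\otimes Q_1}$. For fixed $(q_j)$ this defines a subspace of codimension $2^{Q_1}-1$. The tuples $(q_j)$ form a manifold of smaller dimension, so the union of these subspaces is null. Choose a contraction $x$ outside it. By lower semicontinuity and compactness, there is $\delta>0$ such that the spectrum of $\pi(x)$ has diameter at least $\delta$ for all $\pi\in\Omega$.

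Take $Q=Q_1Q_2$ with $\delta Q_2\ge8L$, and let $x'$ be the sum of the $Q_2$ copies of $x$. Consider an irreducible representation that does not annihilate $(t-\frac12)_+^{\otimes Q}$. Its restriction to each copy of $\cU^{\otimes Q_1}$ has prime kernel, hence the same kernel as a member of $\Omega$. So the spectrum of the image of $x'$ contains an increasing chain with steps at most $2$ and total length at least $8L$. It therefore meets $[4l,4l+2]+4L\mathbb Z$ for every $l$. Take $y_l^\circ\lhd y_l$ to be functions of $x'$ equal to $1$ on this set, with disjoint supports for different $l$.
\end{proof}

\begin{proposition}\label{rooms}
Let $\cA\subseteq D$ be a separable C$^*$-subalgebra and $r\in\N$. Let countably many pairs $z\lll b$ in $\cA$ be given, and finitely many unital subalgebras $B\subseteq\cA$ of finite nuclear dimension. There are positive contractions $R_j^\circ\lhd R_j$ in $D\cap\cA'$, with $R_1,\dots,R_r$ mutually orthogonal, such that for all $j$ and all $C\in\N$,
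\begin{enumerate}[(i)]
\item $C[z]\le[R_j^\circ b]$ for each given pair;
\item $(R_{j+1}\oplus\dots\oplus R_r)^{\oplus C}\dom R_j$ over $D\cap B'$ for each given $B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $m'$ bound the nuclear dimensions of the $B$. Apply Lemma \ref{cones} successively, enlarging $\cA$ each time, to obtain commuting elements $t_r,\dots,t_1$. Let $s_j^\circ\lhd s_j$ be functions of $t_j$ vanishing at $0$, with $s_j^\circ$ a non-zero multiple of $(t_j-\frac12)_+$. When choosing $t_j$, include the pairs $s_kb\lll b$ for $k>j$ and $b\in S_B$. We obtain countably many relations
\[
z\lll s_j^\circ b\quad\text{(given pairs)},\qquad s_kb\lll s_j^\circ b\quad(k>j,\ b\in S_B).
\]

Take $Q$ from Lemma \ref{split} for $L=r(m+1)(m'+1)$. Apply Lemma \ref{cones} a further $Q$ times, each time enlarging $\cA$ and multiplying the right hand sides of these relations by the new element $(t-\frac12)_+$. This gives a $^*$-homomorphism from $\cU^{\otimes Q}$ into the commutant of $\cA$ and the $s_j$. By Lemma \ref{split}, the displayed relations remain true when their right hand sides are multiplied by the image of any $y_l^\circ$.

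Divide the indices $l$ into $r$ groups of equal size. Put $R_j=s_j\sum y_l$ and $R_j^\circ=s_j^\circ\sum y_l^\circ$, summing over the $j$-th group. Then \eqref{mcomp} gives (i). For (ii), divide the group into $m'+1$ sets of size $m+1$, apply \eqref{mcomp} to each set, and use Lemma \ref{central}.
\end{proof}

\section{The absorption theorem}\label{s4}

The results of this section are elementary forms of stable uniqueness (cf.\ \cite{DE}) for a single positive contraction. We write $x\sim_\epsilon y$ if, after adding zero summands, $x$ is within $\epsilon$ of a unitary conjugate of $y$.

\begin{lemma}\label{ladder}
Let $x,y$ be orthogonal positive contractions in a unital C$^*$-algebra. Suppose that for $1\le k<N$ there is $v_k$ with $xv_k=\frac kNv_k$ and $v_k^*v_k=(y-\frac{k+1}N)_+$. Then $\|u^*(x+y)u-x\|\le3/N$ for some unitary $u\in1+\her(x+y)$.
\end{lemma}
\begin{proof}
The ranges of the $v_k$ are orthogonal to each other and to $y$. So $C^*(y,v_1,\dots,v_{N-1})$ is a quotient of the subalgebra of $C_0((0,1],\M_N)$ generated by $\lambda e_{00}$ and the $(\lambda-\frac{k+1}N)_+^{1/2}e_{k0}$. The element $x$ multiplies it as $\operatorname{diag}(0,\frac1N,\dots,\frac{N-1}N)$.

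Let $U_k(\lambda)$ be a rotation in the plane of the basis vectors $\xi_0,\xi_k$, whose angle increases from $0$ to $\pi/2$ over $[\frac{k+1}N,\frac{k+2}N]$ and is constant elsewhere. Put $u=U_{N-1}\cdots U_1$. For $\lambda$ in the $k$-th interval, $u(\lambda)$ sends $\xi_j$ to $\pm\xi_{j+1}$ for $j\le k-2$, and sends the span of $\xi_{k-1},\xi_k$ to the span of $\xi_0,\xi_k$. For $\lambda\le2/N$ it is the identity. The estimate follows pointwise.
\end{proof}

\begin{proposition}\label{absorb}
Let $Z$ be a zero dimensional element over $\cC$. Let $\cI$ be the ideal of $\cC$ generated by the elements $x$ with $x\dom Z^{\oplus k}$ for some $k$. Let $w\in\cC$ be a positive contraction such that, for all $k$ and $1\le j<N$, there is a row $v$ over $\cC$ with $v^*v=Z^{\oplus k}$ and $wv=\frac jNv$.

If $w\oplus0$ is at distance less than $\epsilon$ from a zero dimensional element modulo $\cI$, then $w\sim_{2\epsilon+16/N}w_0$ for some zero dimensional $w_0$.
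\end{proposition}
\begin{proof}
Write $w$ for $w\oplus0$. There is a positive contraction $w'$, congruent to $w$ modulo $\cI$, within $2\epsilon$ of a zero dimensional element. Let $\Delta=\operatorname{diag}(\frac1N,\dots,\frac{N-1}N)$. Lemma \ref{ladder} gives a unitary $U\in C([0,1],\M_N)$ that conjugates $\lambda\oplus\Delta$ to within $3/N$ of $0\oplus\Delta$. Then $V=U(w)U(w')^*$ conjugates $w\oplus\Delta$ to within $6/N$ of $w'\oplus\Delta$, and $V-1$ has entries in $\cI$.

If $z$ is far out in an approximate unit of $\cI$, then $V$ almost commutes with $0\oplus(1-z)\Delta$. Hence $w\oplus z\Delta\sim_{7/N}w'\oplus z\Delta$. After cutting $z$ down slightly, we may assume that $z\Delta\dom Z^{\oplus k}$ for some $k$. Put $\Lambda=Z^{\oplus k}\otimes\Delta$, which is zero dimensional. By Lemma \ref{ladder},
\[
w\sim_{3/N}w\oplus\Lambda\sim_{3/N}w\oplus z\Delta\oplus\Lambda\sim_{7/N}w'\oplus z\Delta\oplus\Lambda\sim_{3/N}w'\oplus\Lambda.\qedhere
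\]
\end{proof}

\section{Tiles}\label{s5}

\subsection{Approximate domination}
From now on, all objects depend on a large integer $s$, which will be the outer index of $D_\omega$. Put $\eta=1/s$. We write $x\approx y$ if $\|x-y\|$ is bounded by a null sequence in $s$ that is \emph{independent of all other choices}. Relations required for all $a\in A$ are measured by summing, with weights $2^{-k}$, over a fixed dense sequence $(a_k)$ of self-adjoint contractions. The letter $C$ denotes integers that may depend on $s$, but not on $\nu$ or on the block or representation under consideration.

A \emph{system} is a Hilbert space or Hilbert module on which $A$ acts by a u.c.p.\ map. Examples are representations, blocks, $A$ and $D$. Another is $H\otimes A$, where $H$ is a finite dimensional system and $A$ acts on $H$ only. A positive contraction $x$ on a system is \emph{almost central} if $xa\approx ax$. For almost central $x,y$, we now write $x\dom y$ if there is a contraction $v$ with
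\[
v^*v\approx x,\qquad yv\approx v,\qquad va\approx av.
\]
This relation is transitive, and it passes to direct sums of any size with no increase in the error. For matrices of fixed size over $D$, it gives the exact relation over $\cC$. We write $x\dom\infty y$ if $x\dom\bigoplus y$ for some, possibly infinite, number of summands.

\begin{lemma}\label{linear}
\begin{enumerate}[(i)]
\item If $x$ has rank at most $d$ and $x\dom\infty y$ on Hilbert spaces, then $x\dom y^{\oplus C}$, where $C$ depends only on $d$ and $s$. Approximate commutation of the witness with one further operator can be preserved.
\item Let $H_j\otimes M_j$, $1\le j\le q$, and $E$ be subspaces of a Hilbert space, with $\dim H_j\le d$ and $\dim E<\infty$. Let $n_j\ge0$ be integers with $\dim M_j\ge qd^2(n_j+\dim E)$ whenever $n_j>0$. Then there are $M_j'\subseteq M_j$ of dimension $n_j$ such that $E$ and the $H_j\otimes M_j'$ are mutually orthogonal.
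\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume that the witness $(v_j)_j$ vanishes on $\ker x$. For each $j$, form the tuple consisting of $v_j^*v_j$, $|(1-y)v_j|^2$, and $|av_j-v_ja|^2$ for $a=a_1,\dots,a_s$ and the further operator. These tuples lie in a vector space of dimension bounded in terms of $d$ and $s$. By Carath\'eodory's theorem, their sum is arbitrarily close to a positive combination of boundedly many of them. Rescale those $v_j$ and discard the others.

(ii) Choose the $M_j'$ in order of increasing $n_j$. At step $j$ there are at most $d(\dim E+(q-1)dn_j)$ linear conditions.
\end{proof}

\subsection{Types and tiles}
Fix functions $\chi_0\rhd\chi_1\rhd\cdots$ that vanish on $[0,\eta/2]$ and equal $1$ on $[\eta,1]$. Choose one stage of the reference models, and call its blocks \emph{types}, denoted by $\alpha$. We take this stage so late that $\sum\phi_i(c_i)\approx1$ and the following holds for $k\le2s$. The element $\chi_k(c_\alpha)$ is almost central and, after multiplication by it, the action of $A$ on $H_\alpha\otimes\overline{(g_\alpha-\eta^4)_+A}\subseteq A$ agrees with $\sigma_\alpha\otimes1$. Here the errors are $\approx0$ for all types of one colour taken together.

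Put $\ty\alpha=\chi_{2s}(c_\alpha)$, and $\ty S=\bigoplus_{\alpha\in S}\ty\alpha$ for a set $S$ of types. Given a unital representation $\pi$, let $M_\alpha$ be the closed range of $\pi((g_\alpha-\eta)_+)$, and let $n_\alpha(\pi)\in\{0,1,\dots,\infty\}$ be its dimension. Then $H_\alpha\otimes M_\alpha$ is a subspace of $H_\pi$. The operators $V_\alpha=(c_\alpha-\eta)_+^{1/2}\otimes\pi((g_\alpha-\eta)_+)^{1/2}$ witness
\begin{equation}\label{types}
1_\pi\dom\bigoplus_\alpha\ty\alpha\otimes1_{M_\alpha}.
\end{equation}
Conversely, $\bigoplus\ty\alpha\otimes1_{M'_\alpha}\dom1_\pi$ whenever $M'_\alpha\subseteq M_\alpha$ and the $H_\alpha\otimes M_\alpha'$ are mutually orthogonal. In both statements the errors add over the $m+1$ colours only.

A \emph{tile} is an almost central element $t$ of a finite dimensional system. An \emph{embedding} of $t$ in another system is an isometry $v$ with $(av-va)t\approx0$. An almost central operator of finite rank, compressed to its range, is an embedded tile. If $t^{\oplus G}\dom1_\pi$, then polar decomposition embeds $t^{\oplus G}$, after we replace $t$ by a cut-down $(t-\epsilon)_+\approx t$ compressed to its range.

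We say that $t$ has \emph{kind} $(S,S')$ if
\[
\ty\alpha\dom t\ \ (\alpha\in S),\qquad t\dom\infty\ty S,\qquad\partial t\dom\infty\ty{S'}.
\]
Such a tile satisfies $t\dom\infty t$. Put $S_\infty(\pi)=\{\alpha:n_\alpha(\pi)=\infty\}$. If $S'=S_\infty(\pi)$, then $(\partial t)^{\oplus k}\dom1_\pi$ for every $k$, by Lemma \ref{linear}.

\begin{lemma}\label{tiles}
There is $d\in\N$, depending only on $s$, such that the following hold.
\begin{enumerate}[(i)]
\item Every unital representation $\pi$ contains an embedded tile $t$ of dimension at most $d$ and kind $(\{\alpha:n_\alpha(\pi)>0\},S_\infty(\pi))$. In particular, $1_\pi\dom\infty t$.
\item For each $G\in\N$ there is $K_0$ such that every unital representation $\pi$ admits an embedding of $t^{\oplus G}$, where $t$ has dimension at most $d$ and kind $(S,S_\infty(\pi))$ for some $S\supseteq\{\alpha:n_\alpha(\pi)\ge K_0\}$.
\end{enumerate}
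\end{lemma}
\begin{proof}
Consider any sequence of representations $\pi_j$. Pass to a subsequence along which each $n_\alpha(\pi_j)$ is constant, or is finite, positive and tends to infinity. Let $S$ be the set of types whose multiplicity is infinite or tends to infinity, and let $S'=S_\infty(\pi_j)$.

The operators $k_j=\sum_{\alpha\notin S}V_\alpha^*V_\alpha$ almost commute with $\pi_j(A)$ and have bounded rank. After passing to a further subsequence, we can identify their ranges so that the $k_j$, and the compressions of each $\pi_j(a)$, converge. By \eqref{types}, an almost central $x$ with $xk_j\approx0$ satisfies $x\dom\infty\ty S$.

Fix a large $i$. A quasicentral approximate unit of the compact operators gives an almost central finite rank operator $t_i$ on $H_{\pi_i}$ with the following property. It equals $1$ on $H_\alpha\otimes M_\alpha$ for $\alpha\notin S'$, and on some non-zero $H_\alpha\otimes\xi$ for each $\alpha\in S'$. By \eqref{types}, it has the kind described in (i).

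For $j\ge i$, let $w$ be the partial isometry identifying the ranges of $k_i$ and $k_j$. Put $\bar k=\min\{1,k_i/\epsilon\}$, where $\epsilon\to0$ so slowly with $s$ that $\bar k$ is almost central. Then $w\bar k^{1/2}$ almost intertwines $\pi_i$ and $\pi_j$. Also $(t_i-\bar k)k_i\approx0$, so $t_i-\bar k\dom\infty\ty S$. For large $j$, Lemma \ref{linear} provides a witness $v'$ for $t_i-\bar k\dom1_{\pi_j}$ whose range is orthogonal to $k_j$. Hence $v=w\bar k^{1/2}+v'$, normalised to be a contraction, witnesses
\begin{equation}\label{recur}
t_i\dom1_{\pi_j},\qquad\text{and}\qquad vv^*k_j\approx k_j.
\end{equation}
This proves (i). For otherwise we could choose $\pi_j$ with no suitable tile of dimension at most $j$, contradicting \eqref{recur}.

For large $j$, we can also choose non-zero subspaces $H_\alpha\otimes\xi_\alpha$ of $H_{\pi_j}$, for $\alpha\in S$, orthogonal to the range of $v$. Choose $t_j$ like $t_i$, and equal to $1$ on these subspaces and on the range of $v$. Then $t=t_j-vv^*$ satisfies $tk_j\approx0$ and $\partial t=\partial t_j+\partial(vv^*)$. It is therefore a tile of kind $(S,S')$. The error bound in this construction does not depend on the sequence.

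For each of the finitely many kinds realised with this error bound, fix one tile, and increase $d$ to bound their dimensions. If (ii) failed for some $G$, we could choose a counterexample $\pi_j$ for $K_0=j$. Pass to a subsequence as above, and let $t$ be the fixed tile of kind $(S,S')$. For large $j$, every type of multiplicity at least $j$ lies in $S$, and $t^{\oplus G}\dom1_{\pi_j}$ by Lemma \ref{linear}. This is a contradiction.
\end{proof}

By compactness, and at the cost of an error $\approx0$, all tiles supplied by Lemma \ref{tiles} can be taken from a finite \emph{standard list} $(H_\psi,\sigma_\psi,t_\psi)_\psi$ depending only on $s$. Its members satisfy
\begin{equation}\label{self}
t_\psi\dom t_\psi^{\oplus C}.
\end{equation}

\subsection{Tilings}
Let $F$ be the direct sum of the matrix algebras of finitely many tiles. Let $\sigma:A\to F$ and $t\in F$ be the direct sums of their data. A \emph{tiling} is a c.p.c.\ order zero map $\tau:F\to D$ with $a\pi_\tau(t)\approx\pi_\tau(\sigma(a)t)$. If $y$ is a positive contraction in its multiplicity algebra, we call $t\otimes y$ \emph{tiled}. Tiled elements, one for each $s$, define a zero dimensional element of $\cC$.

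\begin{proposition}\label{coarse}
Fix $\ell\in\N$. For all large $s$ there are
\begin{itemize}
\item integers $K=K_\nu$ divisible by $\nu$;
\item $2m+2$ tilings $\tau_\gamma$ by the standard list, and positive contractions $y_{\gamma,0}\rhd\dots\rhd y_{\gamma,2\ell+2}$ in their multiplicity algebras, with $y_{\gamma,0}\le\tau_\gamma(1)$;
\item tiled elements $X^\circ\lhd X$ and mutually orthogonal tiled elements $P_1,\dots,P_\ell$,
\end{itemize}
with the following properties, where $\Xi_{\gamma,k}=t\otimes y_{\gamma,k}$, $\Xi_k=\bigoplus_\gamma\Xi_{\gamma,k}$ and $P=\sum P_k$.
\begin{enumerate}[(i)]
\item $Py_{\gamma,0}=0$ and $X^{\oplus s}\dom P_k$. There are $sd$ unitaries $u_l\in D$, almost commuting with $A$, such that the $u_l^*Pu_l$ are mutually orthogonal.
\item For $\omega$-most $\nu$, the representatives satisfy $1\dom\infty\Xi_{2\ell+2}$ and
\[
1\dom(X^\circ)^{\oplus2K}\oplus\Xi_{2\ell+2}^{\oplus2K/\nu}.
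\]
\item For $\omega$-most $\nu$, we have $x^{\oplus K}\dom1^{\oplus(m+1)^2}$ for $x=\partial P_k$ and for $x=\tau_\gamma(\partial t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\nu$. Let $G$ be $\nu$ times the number of types, take $K_0$ from Lemma \ref{tiles}, and put $K=GK_0$. For a block $\rho$ of the reference models, put
\[
n^-_{\alpha\rho}=r_\rho(g_\alpha,2\eta),\qquad n^+_{\alpha\rho}=r_\rho(g_\alpha,\eta^2/2).
\]
In a limit block, the representation $\pi$ on the spectral subspace $\{c\ge\eta\}$ satisfies $\lim n^-_{\alpha\rho}\le n_\alpha(\pi)\le\lim n^+_{\alpha\rho}$. Apply both parts of Lemma \ref{tiles} to $\pi$, and use the transfer principle. At a late stage, each block $\rho$ then admits embeddings of $t_\rho$ and of $t_\rho'^{\oplus G}$, for standard tiles $t_\rho,t'_\rho$, such that $x_\rho=t_\rho\oplus t_\rho'^{\oplus G}$ satisfies
\begin{equation}\label{blockfacts}
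\begin{gathered}
(\partial x_\rho)^{\oplus K}\dom1_\rho,\qquad\ty\alpha\dom x_\rho\ \text{ if }n^-_{\alpha\rho}>0,\\
\ty\alpha^{\oplus n^-_{\alpha\rho}}\dom x_\rho^{\oplus K/G}\ \text{ if }n^+_{\alpha\rho}<K.
\end{gathered}
\end{equation}
The last relation uses $t_\rho$ if $n_\alpha(\pi)<K_0$, and $t'_\rho$ otherwise. The embeddings and the first witness have ranges in $\{c_\rho\ge\eta/2\}$.

Let $\gamma$ specify a colour and one of the two embeddings. The embeddings for $\gamma$ define a $^*$-homomorphism $\iota_\gamma$ from $\bigoplus_\psi B(H_\psi)$ to the finite dimensional algebra of that colour. Put
\begin{gather*}
\tau_\gamma=\Phi(\chi_0\otimes\iota_\gamma(\cdot)),\qquad y'_{\gamma,k}=\Phi(\chi_k\otimes\iota_\gamma(1)),\qquad\Xi'_k=\bigoplus_\gamma t\otimes y'_{\gamma,k},\\
X_k=\bigoplus_{\alpha,\rho}\big(\chi_k(c_\alpha)\otimes\chi_k(g_\rho)\big)^{\oplus\lfloor n^+_{\alpha\rho}/K\rfloor},
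\end{gather*}
where the summands of $X_k$ act on $H_\alpha\otimes A$. As $\nu$ varies, the $\tau_\gamma$ define tilings, by \eqref{act}.

By Lemma \ref{ranks}(i), $[(g_\alpha-(2m+4)\eta)_+]\le\sum_\rho n^-_{\alpha\rho}[(g_\rho-2\eta)_+]$. Inserting this comparison in the second tensor factor of $V_\alpha$ gives
\[
1\dom\bigoplus_{\alpha,\rho}\big(\ty\alpha\otimes\chi_{2s}(g_\rho)\big)^{\oplus n^-_{\alpha\rho}}.
\]
If $n^+_{\alpha\rho}\ge K$, then $n^-_{\alpha\rho}\le2K\lfloor n^+_{\alpha\rho}/K\rfloor$. Together with \eqref{blockfacts}, this yields
\begin{equation}\label{cover}
1\dom\infty\Xi'_{2\ell+2},\qquad1\dom X_{s+4}^{\oplus2K}\oplus(\Xi'_{2\ell+2})^{\oplus K/\nu}.
\end{equation}
Lemma \ref{ranks}(ii) gives
\begin{equation}\label{Xsmall}
K\sum_\rho\lfloor n^+_{\alpha\rho}/K\rfloor[\chi_0(g_\rho)]\le(m+1)[(g_\alpha-\eta^3/8)_+].
\end{equation}
Hence $X_2^{\oplus K}\dom1^{\oplus(m+1)^2}$. Also $\tau_\gamma(\partial t)^{\oplus K}\dom1$, by \eqref{blockfacts}.

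We now place copies of the $X_k$ inside $D$. Use \eqref{Xsmall} to move $\bigoplus_\rho\chi_1(g_\rho)^{\oplus\lfloor n^+_{\alpha\rho}/K\rfloor}$ into $\M_{m+1}(A)$. As $K_\nu\to\infty$, this defines an element $z_\alpha\lll(g_\alpha-\eta^4)_+$ over $D$. Apply Proposition \ref{rooms} with $r=m+2$, with $\cA\supseteq A$, with these pairs, and with the algebras $B_\gamma$ generated by $1$ and the elements $\Phi(g\otimes\iota_\gamma(x))$.

For $\alpha$ of colour $i$, part (i) of that proposition embeds any given matrix amplification of $\her((z_\alpha-\frac12)_+)$ in $\her(R_{i+2}^\circ(g_\alpha-\eta^4)_+)$. Tensor this embedding with $B(H_\alpha)$. The images for different types are orthogonal. So, for $k\ge2$, we may regard the elements $e\otimes X_k$, with $e$ in a matrix algebra of size $s^2d\ell$, as elements of $D$. This identification almost intertwines the actions of $A$, and $R=R_2+\dots+R_{m+2}$ acts as a unit on these elements.

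Let $X$ and $X^\circ$ be copies of $X_{s+3}$ and $X_{s+4}$ in the same position. Let $P_1,\dots,P_\ell$ be orthogonal copies of $X_3\oplus\dots\oplus X_{s+2}$. Then $X^{\oplus s}\dom P_k$. The elements $\partial X_3,\dots,\partial X_{s+2}$ are mutually orthogonal, so $\partial P_k\dom X_2$. This completes (iii). There is room for $sd$ orthogonal copies of $P$. They are conjugate to $P$ by unitaries $\exp(e\otimes X_2)$, where $e$ is a skew-adjoint scalar matrix of norm at most $\pi/2$.

Finally, put $y_{\gamma,k}=y'_{\gamma,k}\chi_k(1-R)$, so that (i) holds. Choose $w_\gamma\in D\cap B_\gamma'$ with $w_\gamma^*w_\gamma=R$ and $R_1w_\gamma=w_\gamma$. For $Y=t\otimes y'_{\gamma,2\ell+2}$, the element $aY$ lies approximately in $B_\gamma$, so $w_\gamma Y$ almost commutes with $A$. Replacing each component $v$ of a witness in \eqref{cover} that maps into $Y$ by the pair $((1-R)^{1/2}v,\,w_\gamma v)$ gives (ii).
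\end{proof}

\section{Nuclear dimension}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality $\ge$ is in \cite[Proposition 2.9]{WZ10}. For the converse, assume that the maximum $n$ is finite. Unitisation preserves nuclear dimension (\cite[Remark 2.11]{WZ10}), so we may assume that $A$ is unital. By \cite[Proposition 2.6]{WZ10}, each countable subset of $J$ or $B$ lies in a separable subalgebra of nuclear dimension at most $n$. Applying this alternately to $J$ and $B$ and taking increasing unions, we reduce to the case where $A$ is separable. If $n=0$, then $J$ and $B$ are AF, and so is $A$ by \cite{Br}. So let $n\ge1$. The previous sections apply with $m=2n+1$.

Fix $N\in\N$ and put $\ell=(n+1)N$. We shall construct positive elements $w_0,\dots,w_n\in\cC$ with sum $1$, each of which is $\sim_{\epsilon_N}$ a zero dimensional element, where $\epsilon_N\to0$ as $N\to\infty$. It follows that the corner embedding $A\to A\otimes\mathbb K$ has nuclear dimension at most $n$. The nuclear dimension of a $^*$-homomorphism is unchanged by co-restriction to a hereditary subalgebra containing its image (\cite[Proposition 1.6]{BGSW}), so $\dimnuc A\le n$.

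\medskip
\emph{Step 1: a fine partition of unity.}
For each large $s$, take the objects of Proposition \ref{coarse}. Enumerate the elements $(a-\epsilon)_+$ with $a\in S_A$ and $\epsilon>0$ rational. For each $\nu$, apply Proposition \ref{merge} to the first $\nu$ of them, with $M=K_\nu$ and $\delta=1/\nu$. Then take a sufficiently late stage of the resulting elements and of models for the $f_i$.

This gives $e_i,f_i,z_i\in D$, commuting with $A$ and with the objects of Proposition \ref{coarse}, such that $\sum e_i=1$ and $(1-z_i)(e_i-f_i)=0$. The models of the $f_i$ are fine for those objects. In Steps 2 and 3 we fix $i$, and write $f=f_i$ and $(\phi,\sigma,c)$ for its model.

\medskip
\emph{Step 2: tiles inside the blocks of $f$.}
Fix $\nu$ and consider a limit block. For $1\le j<s$, apply Lemma \ref{tiles}(i) to the spectral subspace $\{j\eta<c\le(j+1)\eta\}$. The resulting tile has rank at most $d$, so it is almost orthogonal to one of the $sd$ elements $\sigma(u_l^*Pu_l)$. Conjugate it by $\sigma(u_l)$. We call these the \emph{core tiles}. Their sum $t_0$ satisfies
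\begin{equation}\label{core}
\sigma(P)t_0\approx0,\quad(\partial t_0)^{\oplus K}\dom1,\quad t_0\dom\sigma(\Xi_{2\ell+2})^{\oplus C},\quad x\dom t_0^{\oplus C}.
\end{equation}
Here $x$ is any almost central element of rank at most $d$ that is supported in $\{c\ge2\eta\}$ and almost commutes with $c$. The last two relations follow from Proposition \ref{coarse}(ii) and Lemma \ref{tiles}(i), using Lemma \ref{linear}(i) to make $C$ independent of $\nu$. All the witnesses almost commute with $c$.

By the transfer principle, we may take the stage in Step 1 so late that every block has core tiles satisfying \eqref{core}. The tiles and witnesses are supported in $\{c\ge\eta/2\}$.

Let $\beta_j$, $4\le j\le s$, be the tent functions with peak at $j\eta$ and support $[(j-1)\eta,(j+1)\eta]$. For $1\le k\le2\ell$, lift the order zero maps $x\mapsto\beta_j(c)\sigma(x\otimes y_{\gamma,k})$ to order zero maps into the $F_\nu$. In each block, the spectral subspace for $[\eta,1]$ of the image of the unit has the form $\bigoplus_\psi H_\psi\otimes M_{\gamma,k,j,\psi}$. In the limit along $\omega$, the following hold on this subspace:
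\begin{equation}\label{sub}
|c-j\eta|\le\eta,\qquad\sigma(P)=0,\qquad\sigma(x\otimes y_{\gamma,k-1})=\sigma(\tau_\gamma(x))=x\otimes1.
\end{equation}
So it is an embedded direct sum of standard tiles. By Lemma \ref{linear}(ii), there are subspaces $M'\subseteq M$ of dimension $\lfloor\dim M/C\rfloor$, one for each index $(\gamma,k,j,\psi)$, such that the $H_\psi\otimes M'$ are orthogonal to each other and to the core tiles.

These subspaces and the core tiles define a $^*$-homomorphism $\iota:F\to\bF$. Here $F$ has one summand $B(H_\psi)$ for each index $(\gamma,k,j,\psi)$ and each index $(\mathrm{core},j,\psi)$. Let $t\in F$ be the sum of the tiles, and let $\lambda\in F$ be the central element with value $j\eta$. Let $1_k$ be the unit of the core summands together with the summands of index $k$. Then
\[
\sigma(a)\iota(t)\approx\iota(\sigma(a)t),\qquad c\,\iota(1)\approx\iota(\lambda),\qquad\sigma(P)\iota(t)\approx0.
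\]
To see that the errors do not accumulate, note that the number of pairs $(\gamma,k)$ does not depend on $s$, and that the estimates hold for all $\psi$ together. The errors for different $j$ lie in spectral subspaces of $c$ with bounded overlap.

Thus $\tau=\Phi(\chi_0\otimes\iota(\cdot))$ is a tiling. Put $T=\tau(t)$, $T_k=\tau(t1_k)$ and $\tilde f=\Phi(\id\cdot\chi_0\otimes\iota(\lambda))$. The element $\tilde f$ lies in the multiplicity algebra of $\tau$, and
\begin{equation}\label{ftilde}
f\pi_\tau(1)\approx\tilde f\approx\tau(1)\tilde f,\qquad P\pi_\tau(t)\approx0.
\end{equation}

\medskip
\emph{Step 3: comparison of the two families of tiles.}
Write $\dom_f$ for domination over $D$ by a witness that also almost commutes with $f$. Choose positive contractive functions $\theta,\theta'$ such that $\theta$ is $0$ on $[0,4\eta]$ and $1$ on $[5\eta,1]$, while $\theta'$ is $1$ on $[0,5\eta]$ and $0$ on $[6\eta,1]$. We claim that
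\begin{equation}\label{three}
\Xi_k\dom_f\Xi_{k-1}^{\oplus C},\qquad T_k\dom_f\Xi_{k-1}^{\oplus C},\qquad\theta(f)\Xi_k\dom_fT_k^{\oplus C}
\end{equation}
whenever the terms are defined. The first relation follows from \eqref{self}.

For the second, we have $\iota(t1_k)\dom\sigma(\Xi_{k-1})^{\oplus C}$ over $\bF$. This follows from \eqref{core} for the core tiles, and from \eqref{sub} and \eqref{self} for the others. The witness $v$ almost commutes with $c$ and is supported away from $c=0$. By \eqref{act}, $\Phi(\chi_0^{1/2}\otimes v)$ is a witness over $D$.

For the third, fix a block and an index $(\gamma,k,j,\psi)$. Then $t_\psi\otimes1_M\dom\iota(t1_k)^{\oplus C}$, with a witness on whose range $c$ is approximately $j\eta$. If $M'\ne0$, this follows from \eqref{self}, as $\dim M/\dim M'$ is bounded. If $M'=0$, then $\dim M$ is bounded, and it follows from the last relation of \eqref{core}. Use separate copies of the target for different indices. With the same bounded overlap as before, we get
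\[
\sum_j\beta_j(c)\sigma(\Xi_k)\dom\iota(t1_k)^{\oplus C},
\]
with a witness $v$ that almost commutes with $c$. Since $\sum\beta_j=1$ on $[4\eta,1]$, the element $\Phi(\chi_0^{1/2}\otimes v)\theta(f)^{1/2}$ is the required witness.

\medskip
\emph{Step 4: the ideal of errors.}
In this step $xa$ abbreviates $x^{1/2}ax^{1/2}$. Let $x$ be one of the elements $z_i$, $\partial P_k$, $\tau_\gamma(\partial t)$, or the core part of $\tau(\partial t)$ for some colour. Let $a\in S_A$ and let $\epsilon>0$ be rational. For large $s$ and $\omega$-most $\nu$,
\[
K[(xa-\epsilon)_+]\le(m+1)^2[(a-\epsilon/2)_+].
\]
This follows from Proposition \ref{merge}(iii), Proposition \ref{coarse}(iii) or \eqref{core}. Moreover, Proposition \ref{coarse}(ii) gives
\[
[(a-\epsilon/2)_+]\le2K[(X^\circ a-\epsilon/4)_+]+\tfrac{2K}\nu[(\Xi_{2\ell+2}a-\epsilon/4)_+].
\]
Apply Lemma \ref{riesz} for each $\nu$. In $D$ we obtain $(xa-2\epsilon)_+=x_1+x_2$, where
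\begin{equation}\label{demands}
[x_1]\le4(m+1)^3[(X^\circ a-\epsilon/8)_+],\qquad x_2\lll\sum_\gamma(\Xi_{\gamma,2\ell+2}a-\epsilon/8)_+.
\end{equation}

For each $s$, apply Proposition \ref{rooms} once more. Use the countably many pairs in \eqref{demands} that are available for this $s$. Let $\cA$ contain $A$, all the objects constructed so far, and the entries of the witnesses for \eqref{three}, for all colours. For the subalgebras $B$, take
\[
C^*\big(1,f_i,\textstyle\bigoplus_\psi B(H_\psi)\otimes y_{\gamma,k}\big)\qquad\text{and}\qquad C^*\big(1,\Phi(C_0(0,1]\otimes\iota(F))\big),
\]
which have nuclear dimension at most $2$. Take $r=2\ell(2m+3)+1$. Divide $R_1,\dots,R_{r-1}$ into $2\ell$ consecutive groups, and label the members of the $k$-th group $R_{k,T}$ and $R_{k,\gamma}$.

Now let $s\to\omega$, keeping the same notation for the resulting elements over $\cC$. Then
\[
Z=X\oplus R_r\Xi_{2\ell+1}
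\]
is zero dimensional. Let $\cI$ be the corresponding ideal from Proposition \ref{absorb}.

Take $x,a,\epsilon$ as above. By \eqref{demands} and Proposition \ref{rooms}(i), for large $s$ we have $(xa-3\epsilon)_+=v^*v$, where $vv^*$ lies in the hereditary subalgebra generated by
\[
(X^\circ a-\epsilon/8)_+^{\oplus4(m+1)^3}\oplus R_r^\circ(\Xi_{2\ell+2}a-\epsilon/8)_+.
\]
In the limit, $v$ has entries in $\overline{aD_\omega}$ and is fixed by $Z^{\oplus4(m+1)^3}$. By Lemma \ref{central}, $x\in\cI$. By \eqref{sub}, the part of $\tau(\partial t)$ of index $(\gamma,k)$ is at most $\tau_\gamma(\partial t)$. We conclude that
\begin{equation}\label{inI}
e_i-f_i,\quad\partial P_k,\quad\tau_\gamma(\partial t),\quad\tau(\partial t)\ \in\ \cI.
\end{equation}

\medskip
\emph{Step 5: changing tiles by a unitary.}
For $1\le k\le2\ell$, define mutually orthogonal positive contractions
\[
x_k=\begin{cases}\sum_\gamma R_{k,\gamma}\Xi_{\gamma,k}&k\text{ even},\\[2pt]
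R_{k,T}T_k+\sum_\gamma R_{k,\gamma}\theta'(f)\Xi_{\gamma,k}&k\text{ odd}.\end{cases}
\]
Those with $k$ even do not depend on the colour. We claim that, over $\cC\cap\{f\}'$,
\begin{equation}\label{steep}
\sum_{k'>k}x_{k'}\dom x_k\qquad\text{and}\qquad(R_r\Xi_{2\ell+1})^{\oplus L}\dom x_k\quad\text{for all }L.
\end{equation}

We work in $D$, and write $x_k=\sum_bR_bY_b$ as displayed. In both cases the left hand side is Murray--von Neumann equivalent to an element $\mathbf RY$ of the following form. The element $Y$ is a direct sum of terms $T_{k'}$, $\Xi_{\gamma,k'}$ and $\theta'(f)\Xi_{\gamma,k'}$ with $k'>k$. The matrix $\mathbf R$ is diagonal, with entries $R_j$ that come after the $k$-th group.

By \eqref{three}, $Y\dom_f\Xi_k^{\oplus C}$. If $k$ is odd, compose the witness with the column formed by the third witness in \eqref{three} and $(1-\theta(f))^{1/2}$. In either case we obtain $Y\dom_f\bigoplus_bY_b^{\oplus C}$. By treating the summands of $Y$ separately, we can take a witness $(v_b)_b$ over $\cA$ that intertwines $\mathbf R$ with a diagonal matrix $\mathbf R'$ of the same form.

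Each $Y_b$ lies in one of our algebras $B$, and $aY_b$ and $fY_b$ lie approximately in it. Proposition \ref{rooms}(ii) gives a row $W_b$ over $D\cap B'$ with $W_b^*W_b=\mathbf R'$ and $R_bW_b=W_b$. For $a\in A\cup\{f\}$,
\[
aW_bv_b\approx aY_bW_bv_b\approx W_baY_bv_b\approx W_bv_ba.
\]
The element $V=\sum_bW_bv_b$ satisfies $V^*V\approx\mathbf RY$ and $x_kV\approx V$. This proves \eqref{steep}.

Put
\[
p=\sum_{k=1}^\ell\tfrac k\ell x_{2k},\qquad q=\sum_{k=1}^\ell\tfrac k\ell x_{2k-1}.
\]
By \eqref{steep}, Lemma \ref{ladder} applies in $\cC\cap\{f\}'$ to the pair $p,q$ in both orders. So there is a unitary $u\in1+\her(p+q)$, commuting with $f$, such that
\begin{equation}\label{pq}
\|u^*pu-q\|\le6/\ell.
\end{equation}
Since $P(p+q)=0$, it also commutes with every $P_k$.

\medskip
\emph{Step 6: the new partition of unity.}
Let $(\mu_0,\dots,\mu_n):[0,1]\to\mathbb R^{n+1}$ be the piecewise linear path that starts at $0$ and visits the $n+1$ standard basis vectors at times $\frac1{n+1},\dots,\frac{n+1}{n+1}$. Put $\mu=\sum\mu_i$. Discard $P_1,\dots,P_{N-1}$, so that now $P=P_N+\dots+P_\ell$, and define $w_i$ by \eqref{dagger}. The elements $p$ and $P_k$ are mutually orthogonal and commute with the $e_i$. Hence the $w_i$ are positive and sum to $1$.

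As $n\ge1$, for all $i$ and $1\le j<N$ there is $k\ge N$ with $\mu(k/\ell)=1$ and $\mu_i(k/\ell)=j/N$. Then $w_iv=\frac jNv$ whenever $(x_{2k}+P_k)v=v$. By \eqref{steep} and Proposition \ref{coarse}(i), $Z^{\oplus L}\dom x_{2k}+P_k$ for all $L$. So $w_i$ satisfies the spectral hypothesis of Proposition \ref{absorb}.

Fix $i$ and put
\[
w'=(1-\mu(q)-P)f+\mu_i(q)+\sum_k\mu_i(k/\ell)P_k.
\]
The functions $\mu_i$ do not depend on $N$. So, by \eqref{inI} and \eqref{pq}, the distance from $u^*w_iu$ to $w'$ modulo $\cI$ tends to zero as $N\to\infty$. By Proposition \ref{absorb}, it remains to show that $w'\oplus0$ is a limit of zero dimensional elements modulo $\cI$.

We can write $q$ as an orthogonal sum $t\otimes y+\sum_\gamma t\otimes y_\gamma$. Here $y\le\tau(1)$ and $y_\gamma\le\tau_\gamma(1)$ lie in the respective multiplicity algebras, $y$ commutes with $\tilde f$, and $fy_\gamma=0$ because $f\theta'(f)\approx0$. By \eqref{inI} and polynomial approximation, $g(t\otimes y)\equiv t\otimes g(y)$ modulo $\cI$ for all $g\in C_0(0,1]$, and likewise for $y_\gamma$. Using \eqref{ftilde}, we obtain
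\begin{align*}
w'\equiv{}&(1-T-P)f+t\otimes\big((1-\mu(y))\tilde f+\mu_i(y)\big)\\
&+\sum_\gamma t\otimes\mu_i(y_\gamma)+\sum_k\mu_i(k/\ell)P_k\pmod\cI.
\end{align*}

The first term is zero dimensional. Indeed, in the limit $s\to\omega$ it has the model $\big(\phi,\sigma,(1-\iota(t)-\sigma(P))c\big)$. The other terms are tiled, hence zero dimensional.

The terms are also mutually orthogonal modulo $\cI$. The product of the first with $P_k$ is $f\partial P_k$. The product of the first two is $\partial t\otimes\tilde fy'$, where $t\otimes y'$ is the second term. Both products lie in $\cI$ by \eqref{inI}, and all other products vanish.

Therefore, modulo $\cI$, the element $w'\oplus0$ is a limit of conjugates of the direct sum of these terms by unitaries over $\cC$. These conjugates are zero dimensional, and the proof is complete.
\end{proof}

\end{document}
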